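\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\NN}{\mathbf N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}

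\begin{document}

\title[Diverging stiffness on the supersphere]{Diverging stiffness in the two-dimensional $\mathrm{OSp}(2|2)$ supersphere sigma model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 82B20, 60K37; Secondary 58A50, 82B41}
\keywords{Riemannian symmetric superspace, non-linear sigma model, Goldstone phase, dense polymers with crossings, harmonic coordinates, loop erasure}

\begin{abstract}
We prove that the spin stiffness of the sigma model on $\Z^2$ with target the supersphere $\mathbb S^{1|2}$ diverges with the system size $L$, at least like a power of $\log L$. This holds at every temperature and for a large class of nearest-neighbour actions. It establishes, at loop weight zero, the flow to weak coupling that underlies the Goldstone phase predicted by Jacobsen, Read and Saleur. For the heat kernel action on the universal cover of the supersphere, we obtain the lower bound $\sqrt{\log L}$. The proofs are non-perturbative. They combine an exact formula for the stiffness as the conductance of a non-reversible random walk with a rigidity property of harmonic coordinates in the plane.
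\end{abstract}

\maketitle

\section*{Introduction}

The supersphere $\mathbb S^{1|2}=\mathrm{OSp}(2|2)/\mathrm{OSp}(1|2)$ is the Riemannian symmetric superspace defined by the equation $S\cdot S=1$, where
\[
S=(S^1,S^2,\xi,\eta),\qquad S\cdot S'=S^1S'^1+S^2S'^2+\xi\eta'+\xi'\eta .
\]
It is the boundary of Zirnbauer's super-hyperbolic disc \cite{Z}, and the smallest of the boundaries of volume zero that occur in the Fourier inversion theorem of Alldridge and Palzer \cite{AP}. The $\sigma$-model with this target on the grid $\Lambda=[0,1]^2\cap L^{-1}\Z^2$ has the partition function
\begin{equation}\label{eq:Z}
Z_L(\eps)=\int\prod_{x\in\Lambda^\circ}DS_x\prod_{\{x,y\}}f(S_x\cdot S_y),\qquad
S_x=(\cos\eps x_1,\sin\eps x_1,0,0)\ \text{ on }\partial\Lambda .
\end{equation}
Here $DS$ is the invariant Berezinian density, the second product runs over nearest neighbours, and the standard weight is $f(t)=e^{\beta t}$. The response to the twist $\eps$,
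\begin{equation}\label{eq:K}
K_L=-\partial_\eps^2\big|_{\eps=0}\log Z_L(\eps),
\end{equation}
is the \emph{stiffness}. It is the inverse of the running coupling constant at the scale $L$.

Analysis on symmetric superspaces was developed largely in order to compute such quantities. In the $\sigma$-models of disordered systems the stiffness is the conductance, and its behaviour as $L\to\infty$ separates insulators from metals. In one dimension, the question is answered by Fourier analysis on the target \cite{Z}. For the super-hyperbolic disc, there is an ordered phase in three dimensions \cite{DSZ} and none in two \cite{BHS}. The subject of this paper is the possibility of metallic behaviour in \emph{two} dimensions.

For an ordinary sphere, the positivity of the Gibbs measure bounds $K_L$ by its spin-wave value. No such bound is available for the supersphere $\mathbb S^{m-1|2n}$, and perturbation theory predicts
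\begin{equation}\label{eq:pred}
K_L\sim\frac{2-N}{2\pi}\log L\qquad\text{when }N=m-2n<2 .
\end{equation}
Read and Saleur \cite{RS} and Jacobsen, Read and Saleur \cite{JRS} argued that the resulting \emph{Goldstone phase} describes dense loops of weight $N$ as soon as the loops are allowed to cross. Their main example is the case $N=0$ of dense polymers, which is the model \eqref{eq:Z}. The evidence comes from perturbation theory, numerics, and the Bethe ansatz at an integrable point \cite{MNR,JRS,GJS}. See \cite{NSSO} for Equation \eqref{eq:pred} and for the analogy with the two-dimensional symplectic metal. We know of no earlier proof that $K_L$ is unbounded in the model \eqref{eq:Z}, even for large $\beta$.

\medskip\noindent
Our main result (Theorem \ref{th:main}) is that there is an absolute constant $\gamma>0$ with
\begin{equation}\label{eq:main}
K_L\geq(\log L)^\gamma\qquad\text{for all large }L .
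\end{equation}
This holds for $f(t)=e^{\beta t}$ at \emph{every} $\beta>0$, and more generally for every admissible weight in the sense of Definition \ref{def:adm}. Thus the running coupling tends to zero from any initial value. The model has no massive phase and no fixed point of finite stiffness.

For $f(t)=t$, the result has an elementary meaning (Corollary \ref{cor:loops}). Pair the four edges at each interior vertex in one of the three possible ways, uniformly at random subject to the absence of closed loops. Then the expected sum of the squared end-to-end distances of the resulting strands diverges, although the square has side one.

We also treat the universal cover of $\mathbb S^{1|2}$, which has the same perturbation theory but no vortices. For the heat kernel action, a different argument gives the exponent $\gamma=\frac12$ (Theorem \ref{th:cover}).

The proof of Equation \eqref{eq:main} has three steps. First, a Fourier transform on each edge turns the model into a positive measure on divergence-free flows. Each flow defines a non-reversible random walk. The supersymmetry becomes a detailed balance relation for the reversal of loop-erased paths and cycles, and it implies that $K_L$ is the mean energy of a harmonic coordinate of this walk.

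Second, we call a square \emph{flat} if it carries harmonic coordinates that are nearly affine and have nearly constant energy density. In a flat square the walk resembles Brownian motion, so it erases macroscopic cycles. But reversing a single such cycle changes a winding number by two, and we show that this destroys flatness. By detailed balance, a definite fraction of the squares at each scale is therefore not flat.

Third, a map of moderate energy is flat almost everywhere in some region at some scale. Hence the energy must be large.

The underlying mechanism, the enhancement of diffusion by a divergence-free drift, is well understood when the drift is the curl of a Gaussian free field \cite{TV,CHT,CMOW,ABK}. Those works use the Gaussian structure or independence between scales. Our drift has neither property, and we use no information on its correlations.

We do not obtain the predicted exponent $\gamma=1$, nor the convergence to a free field, and the method is specific to $N=0$. These questions remain open.

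\medskip\noindent
Section \ref{sec:prelim} fixes the notation. Sections \ref{sec:walk} and \ref{sec:flat} contain the first two steps. Section \ref{sec:main} contains the third step and the two theorems.

\section{Preliminaries and notation}\label{sec:prelim}

As in \cite{AP}, superfunctions have complex coefficients. We use the coordinates $\theta\in\R/2\pi\Z$ and $\bar\psi,\psi$ on $\mathbb S^{1|2}$ given by
\[
S^1+iS^2=e^{i\theta},\quad S^1-iS^2=e^{-i\theta}(1-\bar\psi\psi),\quad
\eta=e^{i\theta}\psi,\quad 2\xi=e^{-i\theta}\bar\psi .
\]
The invariant density is obtained from the flat one by inserting $\delta(S\cdot S-1)$. In these coordinates it is a constant multiple of $d\theta\,\partial_{\bar\psi}\partial_\psi$. The constant does not affect $K_L$. We have
\[
S\cdot S'=\cos(\theta'-\theta)+\tfrac12\bigl(e^{i(\theta'-\theta)}\bar\psi-e^{i(\theta-\theta')}\bar\psi'\bigr)(\psi'-\psi),
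\]
and the second summand has square zero.

Let $f$ be smooth near $[-1,1]$, and define even sequences $w$ and $g$ by
\[
f(\cos\theta)=\sum_{j\in\Z}w(j)e^{ij\theta},\qquad \tfrac12f'(\cos\theta)=\sum_{j\in\Z}g(j)e^{ij\theta}.
\]
Then
\begin{equation}\label{eq:edge}
f(S\cdot S')=\sum_je^{ij(\theta'-\theta)}\bigl[w(j)+g(j-1)\bar\psi(\psi'-\psi)+g(j+1)\bar\psi'(\psi-\psi')\bigr].
\end{equation}
Differentiating $f(\cos\theta)$ gives
\begin{equation}\label{eq:shift}
g(j-1)-g(j+1)=j\,w(j).
\end{equation}
This is the Fourier transform of the operator $\sin(\theta)^{-1}\partial_\theta$, the compact counterpart of the shift operator of \cite[Section 2.2]{AP}. If $w\geq0$, then Equation \eqref{eq:shift} and the decay of $g$ imply $g\geq0$.

\begin{definition}\label{def:adm}
The weight $f\neq0$ is \emph{admissible} if $w\geq0$ and there is $s\in(0,1]$ with
\begin{equation}\label{eq:adm}
s(1+|j|)\,w(j)\leq g(j-1)+g(j+1)\leq s^{-1}(1+|j|)\,w(j)\qquad\text{for all }j\in\Z .
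\end{equation}
\end{definition}

For $f(t)=e^{\beta t}$, $\beta>0$, we have $w(j)=I_j(\beta)$, and for $j\geq0$ the middle term equals $jI_j(\beta)+\beta I_{j+1}(\beta)$. Since $0<I_{j+1}\leq I_j$, this weight is admissible. For $f(t)=t^n$, $n\geq1$, the middle term equals $nw(j)$. Hence every non-zero polynomial with non-negative coefficients and without constant term is admissible.

We write $\partial\Lambda$ for the set of vertices on the boundary of $[0,1]^2$, and $\Lambda^\circ=\Lambda\setminus\partial\Lambda$. An \emph{edge} is a pair of nearest neighbours of which at least one lies in $\Lambda^\circ$. For a square $P$, we denote by $\lambda P$ its concentric dilate. Matrices carry the product $A:B=\tr A^tB$ and the associated norm. The letter $C$ stands for absolute constants, and $C_s$ for constants depending only on $s$.

\section{A random walk formula for the stiffness}\label{sec:walk}

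Throughout, $f$ is admissible.

\subsection{Flows}\label{subs:flows}

A \emph{flow} is an antisymmetric integer-valued function $j$ on the oriented edges such that $w(j_{xy})>0$ on every edge and $\sum_yj_{xy}=0$ for all $x\in\Lambda^\circ$. Flows exist: take a constant in the support of $w$ on all edges pointing east or north.

To a flow we attach the rates $k_{xy}=g(j_{xy}-1)/w(j_{xy})\geq0$. They satisfy
\begin{equation}\label{eq:k}
k_{xy}-k_{yx}=j_{xy},\qquad s(1+|j_{xy}|)\leq k_{xy}+k_{yx}\leq s^{-1}(1+|j_{xy}|).
\end{equation}
For functions $v$ on vertices and antisymmetric functions $A$ on oriented edges, set
\[
\cL v(x)=\sum_yk_{xy}(v_y-v_x),\qquad \cE(v)=\sum_{x,y}k_{xy}|v_y-v_x|^2,\qquad J(A)=\sum_{x,y}k_{xy}A_{xy}.
\]
Thus $J(A)=\sum_{\{x,y\}}j_{xy}A_{xy}$, and $\cE(v)\geq s\sum_e|\nabla_ev|^2$. We call $v$ \emph{harmonic} at $x$ if $\cL v(x)=0$.

When $\partial\Lambda$ is merged into a single vertex, the total rates into and out of each vertex agree. The graph is connected and $k_{xy}+k_{yx}>0$, so the Markov chain with rates $k$ is irreducible. For $V\subseteq\Lambda$, let $T_V$ be the determinant of the restriction of $-\cL$ to $\Lambda^\circ\setminus V$. Then $T(j):=T_\varnothing$ is positive, by the matrix-tree theorem.

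\begin{lemma}\label{lem:flows}
Let $\PP$ be the probability measure on flows proportional to $T(j)\prod_ew(j_e)$. Then $K_L=\EE\,J(dx_1)^2$, where $(dx_1)_{xy}=y_1-x_1$.
\end{lemma}

\begin{proof}
Insert Equation \eqref{eq:edge} into Equation \eqref{eq:Z}. Terms with $w(j)=0$ vanish by Equation \eqref{eq:adm}. In the others, the bracket equals
\[
w(j_{xy})\exp\bigl(k_{xy}\bar\psi_x(\psi_y-\psi_x)+k_{yx}\bar\psi_y(\psi_x-\psi_y)\bigr).
\]
The integrals over $\theta$ force $j$ to be a flow and leave the phase $e^{i\eps J(dx_1)}$. The odd integrals give $T(j)$. Hence $Z_L(\eps)/Z_L(0)=\EE\,e^{i\eps J(dx_1)}$. All moments of $j$ are finite, since $w$ decays rapidly.
\end{proof}

For $f(t)=e^{\beta t}$, expansions of this type are known as formul\ae{} for the local times of Markov chains \cite{BHK,HKST}.

\subsection{Reversal of cycles}\label{subs:rev}

Fix a flow. The \emph{excursion measure} $\NN$ gives the weight $k_{ay}$ to a first step from $a\in\partial\Lambda$ to $y$, after which the chain runs until it returns to $\partial\Lambda$. By stationarity, the $\NN$-integral of the number of steps from $x$ to $y$ is $k_{xy}$.

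Chronological loop erasure splits an excursion into oriented simple cycles in $\Lambda^\circ$ and a residual path from $\partial\Lambda$ to $\partial\Lambda$. For a cycle or residual path $c$, let $\pi_j(c)$ be the $\NN$-integral of the number of times that $c$ occurs. This is the usual cycle decomposition of a stationary chain \cite{JQQ}.

We write $\bar c$ for the reversal of $c$. We regard $c$ as a unit flow and set $j^c=j-2c$.

\begin{proposition}\label{prop:balance}
Suppose that $c$ uses no edge twice and that $\pi_j(c)>0$. Then $j^c$ is a flow, and
\begin{equation}\label{eq:balance}
\PP(j)\,\pi_j(c)=\PP(j^c)\,\pi_{j^c}(\bar c).
\end{equation}
\end{proposition}

\begin{proof}
Denote the product of the rates along a path by $k(\cdot)$. Let $\omega$ be a self-avoiding path from $\partial\Lambda$ to $x\in\Lambda^\circ$ through $\Lambda^\circ$. By the standard formula for loop-erased walks \cite[Chapter 9]{LL}, the $\NN$-integral of the number of times at which the current loop erasure is $\omega$ and the next step leads to $y$ equals $k(\omega)k_{xy}T_\omega/T(j)$. Hence
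\[
\pi_j(c)=k(c)\,R_c/T(j).
\]
Here $R_c=T_c$ for a residual path. For a cycle, $R_c=\sum_\omega k(\omega)T_{\omega\cup c}$, summed over the self-avoiding paths $\omega$ from $\partial\Lambda$ that end at their first visit to $c$.

In both cases, $R_c$ depends neither on the orientation of $c$ nor on the values of $j$ along $c$. The left-hand side of Equation \eqref{eq:balance} is therefore proportional to
\[
R_c\prod_{e\notin c}w(j_e)\prod_{(x,y)\in c}g(j_{xy}-1).
\]
For $(x,y)\in c$, we have $j^c_{yx}-1=1-j_{xy}$. Since $g$ is even, the last expression is unchanged when $(j,c)$ is replaced by $(j^c,\bar c)$. Finally, $g(j_{xy}-1)>0$ implies $w(j_{xy}-2)>0$ by Equation \eqref{eq:adm}, so $j^c$ is a flow.
\end{proof}

\begin{proposition}\label{prop:ward}
Let $u:\Lambda\to\R^2$ be harmonic on $\Lambda^\circ$, with $u(x)=x$ on $\partial\Lambda$. Then
\begin{equation}\label{eq:ward}
K_L=\tfrac12\,\EE\,\cE(u).
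\end{equation}
\end{proposition}

\begin{proof}
Let $c$ range over the residual paths, and let $c_1$ be the horizontal displacement of $c$. Then $J:=J(dx_1)=\sum_c\pi_j(c)c_1$. A residual path that uses an edge twice has $c_1=0$. Thus Equation \eqref{eq:balance} gives
\[
\EE J^2=\EE\sum_c\pi_j(c)\,c_1J=\EE\sum_c\pi_j(c)(-c_1)(J-2c_1),
\]
that is, $\EE J^2=\EE\sum_c\pi_j(c)c_1^2$.

The last sum is the $\NN$-integral of the squared total increment of the first component $u^1$ along an excursion. After the first step, $u^1$ is a martingale, so the increments are orthogonal and the sum equals $\cE(u^1)$. The two components of $u$ have the same mean energy, by symmetry.
\end{proof}

\begin{remark}
In particular, $K_L\geq s(1-L^{-1})$. The proof works on any connected finite graph with boundary on which flows exist. It bounds the stiffness from \emph{below} by $s$ times the ordinary Dirichlet energy of the twist.
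\end{remark}

We shall also use a discrete It\^o formula. Let $U$ map vertices to $\R^d$, and let $\alpha=a(z)\cdot dz$ be a smooth $1$-form on $\R^d$. Define $(U^*\alpha)_{xy}$ as the integral of $\alpha$ over the segment from $U_x$ to $U_y$. With $\Delta=U_y-U_x$, Taylor's formula gives
\begin{equation}\label{eq:ito}
\sum_yk_{xy}(U^*\alpha)_{xy}=a(U_x)\cdot\cL U(x)+\sum_yk_{xy}\int_0^1(1-t)\,\nabla a(U_x+t\Delta):\Delta\otimes\Delta\,dt .
\end{equation}

\subsection{Capacities}

In this subsection, $\partial\Lambda$ is merged into one vertex. Then $\sum_x\cL v=0$ and $-\sum_xv\cL v=\frac12\cE(v)$ for all real $v$, and the transpose $\cL^*$ generates the chain with rates $k_{yx}$.

Let $A,B$ be disjoint sets of vertices with $\partial\Lambda\subseteq A$. Let $p$ be $0$ on $A$, $1$ on $B$, and harmonic elsewhere. We set $\capa(A,B)=\capa(B,A)=\frac12\cE(p)$. Compare \cite{GL} for capacities of non-reversible chains.

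\begin{lemma}\label{lem:cap}
\leavevmode
\begin{enumerate}
\item The $\NN$-integral of the number of passages from $A$ to $B$ is $\capa(A,B)$. The same holds for passages from $B$ to $A$.
\item If $F=0$ on $A$ and $F=1$ on $B$, then $\capa(A,B)\leq\sum_x|\cL F(x)|$.
\item If $v$ is harmonic outside $A$, then $\sum_{x\in B}\sum_yk_{xy}|v_y-v_x|^2\leq\capa(A,B)\sup|v|^2$.
\item If $c$ is a simple cycle in $\Lambda^\circ$ and $j^c$ is a flow, then the capacity for $j^c$ is at most $C_s$ times the capacity for $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first integral in (1) is $\sum_A\cL p=-\sum_B\cL p=-\sum p\cL p$. Each passage to $B$ is followed by a passage to $A$.

Define $p^*$ like $p$, but for $\cL^*$. For $F$ as in (2), the sum $-\sum p^*\cL F=-\sum_B\cL^*p^*$ is independent of $F$. Taking $F=p$ shows that it is the capacity. As $0\leq p^*\leq1$, this proves (2).

The left-hand side of (3) is at most
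\[
\sum p^*\cL|v|^2=\sum|v|^2\cL^*p^*\leq\sup|v|^2\sum_A\cL^*p^*=\sup|v|^2\,\capa(A,B).
\]

For (4), mark the objects attached to $j^c$ with a prime. By Equation \eqref{eq:k}, the forms $\cE$ and $\cE'$ are comparable up to a factor $C_s$. The function $v=p'-p$ vanishes on $A\cup B$, so $\frac12\cE'(v)=\sum v(\cL'-\cL)p$. With $\sigma=k_{xy}+k_{yx}$, an edge $(x,y)$ of $c$ contributes
\[
-\tfrac12(\sigma'-\sigma)(v_y-v_x)(p_y-p_x)-(v_x+v_y)(p_y-p_x)
\]
to this sum, and other edges do not contribute. The first terms add up to at most $C_s\sqrt{\cE(v)\cE(p)}$.

The second term is antisymmetric in $(x,y)$. Its sum along $c$ is therefore, up to sign, the sum of its circulations around the faces enclosed by $c$. On each face, we may subtract a constant from $v$. This gives the same bound. Hence $\cE(v)\leq C_s\cE(p)$, and (4) follows.
\end{proof}

\section{Flat squares}\label{sec:flat}

Let $M$ be an integer, large in terms of $s$, and let $\delta=M^{-C_0}$. We write $a\lesssim b$ if $a\leq M^Cb$, where $C$ is absolute and independent of $C_0$. The absolute integer $C_0$ is chosen so large that the finitely many quantities below that are $\lesssim\delta^{1/4}$ are at most $M^{-1}$.

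\subsection{Basic setup}

Let $P$ be a lattice square in $\Lambda^\circ$, centred at a vertex, whose side is at least $\delta^{-2}$ lattice spacings. In this section, we rescale the plane so that $P=[-1,1]^2$. We divide $P$ into half-open squares of side $\delta$, called \emph{cells}. For a map $u$ from the vertices of $P$ to $\R^2$ and an interior vertex $x$ of $P$, let
\[
m(x)=\sum_yk_{xy}\,(u_y-u_x)\otimes(u_y-u_x).
\]
We regard $m$ as a matrix-valued measure.

\begin{definition}
The square $P$ is \emph{flat} for the flow $j$ if there are a map $u$, harmonic at the interior vertices of $P$, and a symmetric matrix $0\leq\Sigma\leq M$, such that
\begin{equation}\label{eq:flat}
\max_{x\in P}|u(x)-x|\leq\delta,\qquad\sum_{\text{cells }S}|m(S)-\delta^2\Sigma|\leq\delta .
\end{equation}
\end{definition}

Flatness depends only on the values of $j$ on edges with an endpoint in the interior of $P$. Let
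\[
r=\frac1{200M},\qquad\mathbb A=\{x:r\leq|x|\leq\tfrac18\},
\]
and let $\cW$ be the set of oriented simple lattice cycles in $\mathbb A$ that surround the origin.

\begin{proposition}\label{prop:notflat}
There is $\kappa=M^{-C}$ with the following property. Conditionally on the values of $j$ on all edges with an endpoint outside $\mathbb A$, the probability that $P$ is not flat is at least $\kappa$.
\end{proposition}

The proof takes up the rest of this section. We begin with three consequences of flatness.

First, $\Sigma\geq M^{-1}$. Indeed, for a unit vector $\zeta$, the function $\zeta\cdot u$ changes by at least $1$ along every row, or along every column, of interior vertices. By the Cauchy--Schwarz inequality, $\zeta^tm(P)\zeta\geq s/2$.

Second, $\tr m(P)\lesssim1$. For smooth $\Phi$ and interior vertices $x$, harmonicity gives
\begin{equation}\label{eq:taylor}
\bigl|\cL(\Phi\circ u)(x)-\tfrac12\nabla^2\Phi(x):m(x)\bigr|\leq C\delta\sup_{2P}|\nabla^3\Phi|\,\tr m(x).
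\end{equation}

Third, suppose that $A$ contains all vertices outside $\{|x|<\frac78\}$ and has distance at least $M^{-2}$ from $B$. Then
\begin{equation}\label{eq:capflat}
\capa(A,B)\lesssim1 .
\end{equation}
To see this, apply Lemma \ref{lem:cap}(2) to $F=\Phi\circ u$, extended by zero. Here $\Phi$ is a cut-off function that is $1$ within distance $\delta$ of $B$ and $0$ at distance $\frac12M^{-2}$ or more.

\subsection{The rate of winding cycles}

Assume that $P$ is flat for $j$. We introduce \emph{adapted coordinates} $z$ by $x=(100\sqrt M)^{-1}\Sigma^{1/2}z$. The region $\frac12\leq|z|\leq10$ lies in $\mathbb A$. Put $t=\frac1{100}$.

\begin{lemma}\label{lem:exit}
In adapted coordinates, let $z$ be a vertex with $|z|\leq6$, and let $z'$ be a point with $\frac t2\leq|z'-z|\leq2t$. Consider the disc with centre $z$ and radius $|z'-z|$. With probability at least $C^{-1}$, the chain started at $z$ leaves this disc at a point within distance $\frac t5$ of $z'$.
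\end{lemma}

\begin{proof}
There is a polynomial $q$, harmonic in the adapted coordinates, which is $1$ at the centre of the disc and at most $-1$ on the part of its boundary at distance at least $\frac t{10}$ from $z'$. We can obtain all these polynomials from a single one by similarities, so $q\leq C$ near the disc. In the coordinates $x$, which we use from now on, we have $\Sigma:\nabla^2q=0$, and the derivatives of $q$ up to order three are $\lesssim1$ on $2P$.

Let $\Omega$ be the set of vertices in the open disc, and let $X$ be the exit point from $\Omega$. Put $v(x)=E_x\,q(u(X))-q(u(x))$ on $\Omega$, and $v=0$ elsewhere. Then $|v|\lesssim1$. It suffices to prove $|v|\lesssim\delta^{1/4}$, since this gives $E\,q(X)\geq\frac12$ for the chain started at the centre.

On $\Omega$, we have $\cL v=-\cL(q\circ u)$. With $G=v\nabla^2q$, Equation \eqref{eq:taylor} gives
\begin{equation}\label{eq:Ev}
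\Bigl|\cE(v)-\sum_xG(x):m(x)\Bigr|\lesssim\delta .
\end{equation}
In particular, $\cE(v)\lesssim1$.

We claim that for every square $S$ of side $b\in[\delta,\frac1{10}]$ meeting $\Omega$,
\begin{equation}\label{eq:osc}
\osc_Sv\lesssim b+\Bigl(\sum_{e\subseteq3S}|\nabla_ev|^2\Bigr)^{1/2}.
\end{equation}
By the Cauchy--Schwarz inequality, there is a lattice square $S'$ between $S$ and $3S$ such that the oscillation of $v$ on $\partial S'$ is at most $C$ times the square root. Stop the chain on reaching $\partial S'$ or leaving $\Omega$. Up to an error $\osc_{S'}(q\circ u)\lesssim b$, each value of $v$ in $S'$ is an average of values on $\partial S'$ and on $S'\setminus\Omega$. The latter values are zero. If they occur, then by convexity a corner of $S'$ lies outside $\Omega$, so zero is also a value on $\partial S'$. This proves Equation \eqref{eq:osc}.

Summing the squares over the cells gives $\sum_S(\osc_SG)^2\lesssim1$, hence $\delta^2\sum_S\osc_SG\lesssim\delta$. On each cell, replace $G$ by one of its values. Since $G:\Sigma=0$ everywhere, Equation \eqref{eq:flat} gives
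\[
\Bigl|\sum_xG(x):m(x)\Bigr|\lesssim\sum_S|m(S)-\delta^2\Sigma|+\delta^2\sum_S\osc_SG\lesssim\delta .
\]
Thus $\cE(v)\lesssim\delta$. By the Poincar\'e inequality, the mean of $v^2$ over $P$ is $\lesssim\delta$. So every square of side $\delta^{1/4}$ contains a vertex where $|v|\lesssim\delta^{1/4}$. Equation \eqref{eq:osc} with $b=\delta^{1/4}$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:lower}
If $P$ is flat for $j$, then $1\lesssim\sum_{c\in\cW}\pi_j(c)$.
\end{lemma}

\begin{proof}
In adapted coordinates, consider the polygon with the successive corners
\begin{gather*}
(3,-4),\ (3,3),\ (-3,3),\ (-3,-3),\ (4,-3),\ (4,-4),\\
(1,-4),\ (1,1),\ (-1,1),\ (-1,-1),\ (2,-1).
\end{gather*}
It forms two lassos around the origin, the first outside and the second inside the square $U=(-\frac52,\frac52)^2$. Divide it into steps of length $t$, and let $B$ be the set of vertices within distance $\frac t5$ of its starting point. By Lemma \ref{lem:exit}, the chain started anywhere in $B$ follows the polygon step by step, within distance $2t$, with probability at least $C^{-1}$. We claim that it then erases a cycle in $\cW$, whatever its past.

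Consider the time at which the chain arrives near $(1,-4)$. Its trace since the visit to $B$ separates $U$ from $\partial\Lambda$, because lattice paths that cross share a vertex. The current loop erasure consists of an initial segment of the old one, stopped at its first vertex on this trace, followed by vertices of the trace. It therefore avoids $U$.

Next consider the time at which the chain arrives near $(0,-1)$. The part of the loop erasure after its last vertex outside $U$ consists of new vertices. It runs along the polygon from $(1,-\frac52)$ through $(1,1)$, $(-1,1)$ and $(-1,-1)$ to $(0,-1)$. On its way to $(2,-1)$, the chain must hit the first, vertical side of this path near $(1,-1)$. Until then, it only erases loops near the last side of the polygon. The cycle erased at that hit runs once around the square $[-1,1]^2$, so it belongs to $\cW$. This proves the claim.

Let $A$ consist of all vertices not in the interior of $P$. Each passage from $A$ to $B$ gives one such attempt, and a successful attempt ends before the next visit to $A$. By the strong Markov property and Lemma \ref{lem:cap}(1), $\sum_\cW\pi_j(c)\geq C^{-1}\capa(A,B)$. The set $B$ contains a fraction $M^{-C}$ of the vertices of $P$, so $1\lesssim\capa(A,B)$ by the Poincar\'e inequality.
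\end{proof}

\begin{lemma}\label{lem:upper}
Let $P$ be flat for $j$, and let $j'=j^c$ be a flow, where $c\in\cW$. Then $\sum_{c'\in\cW}\pi_{j'}(c')\lesssim1$.
\end{lemma}

\begin{proof}
Let $F$ be a $C$-Lipschitz function that equals $x_1$ for $|x|\leq\frac18$ and vanishes for $|x|\geq\frac14$. With $\rho=r/2$ and $i\in\Z$, set $A_i=\{F\leq i\rho\}$ and $B_i=\{F\geq(i+1)\rho\}$. For each $i$, one of the two sets contains $\{F=0\}$.

Along an excursion, define an integer $G$ by the rule that $G>i$ exactly when $B_i$ has been visited more recently than $A_i$. Then $|G-F/\rho|<1$ at all times. The total variation of $G$ is the number of passages between $A_i$ and $B_i$, in either direction, summed over $i$.

Perform the loop erasure on the excursion, keeping the value of $G$ attached to each time. Deleting times never increases the total variation. Suppose a cycle of $\cW$ is erased, with attached values $G_0,\dots,G_l$. Then $|G_l-G_0|\leq1$, since these two values belong to the same vertex. Moreover $\osc G\geq2$ on the cycle, since $\osc F\geq4\rho$ there. The erasure therefore lowers the total variation by at least $2\osc G-2|G_l-G_0|\geq2$.

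By Lemma \ref{lem:cap}(1), the sum in the assertion is thus at most $\sum_i\capa(A_i,B_i)$, with the capacities taken for $j'$. The number of non-zero terms is $\lesssim1$. Each of them is $\lesssim1$, by Lemma \ref{lem:cap}(4) and Equation \eqref{eq:capflat}.
\end{proof}

\subsection{Rigidity}

\begin{lemma}\label{lem:rigid}
Let $j$ and $j'=j^c$ be flows, where $c\in\cW$. Then $P$ is not flat for both.
\end{lemma}

\begin{proof}
Suppose that it is, with maps $u$ and $u'$. Let
\[
\alpha=a(z)\cdot dz=\frac1{2\pi}\chi(|z|)\,d\arg z,
\]
where $\chi$ is supported in $[\frac r8,\frac34]$ and equals $1$ on $[\frac r4,\frac12]$. We may assume that the derivatives of $a$ up to order two are $\lesssim1$. We extend $u^*\alpha$ and $u'^*\alpha$ by zero outside $P$. The polygon $u(c)$ lies in the region where $\chi=1$ and winds once around the origin. Hence
\begin{equation}\label{eq:two}
|J(u^*\alpha)-J'(u^*\alpha)|=2,
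\end{equation}
where $J'$ is attached to $j'$. We show that both terms are small.

By Equations \eqref{eq:ito} and \eqref{eq:flat}, $J(u^*\alpha)$ differs from $\frac12\int\nabla a:\Sigma$ by an error $\lesssim\delta$. This integral vanishes, because $\Sigma$ is constant. The same argument applies to $j'$ and $u'$. Thus
\begin{equation}\label{eq:small}
|J(u^*\alpha)|\lesssim\delta,\qquad|J'(u'^*\alpha)|\lesssim\delta .
\end{equation}

It remains to compare $J'(u'^*\alpha)$ with $J'(u^*\alpha)$. For $(z,\zeta)\in\R^2\times\R^2$, let $\varphi(z,\zeta)$ be the integral of $\alpha$ over the segment from $z$ to $z+\zeta$. The homotopy formula reads
\[
(z+\zeta)^*\alpha-z^*\alpha=d\varphi+\tilde\alpha,\qquad
\tilde\alpha=\int_0^1(\curl a)(z+\lambda\zeta)\,\det(\zeta,dz+\lambda\,d\zeta)\,d\lambda .
\]
Put $v=u'-u$ and $U=(u,v)$, so that $|v|\leq2\delta$. The function $\varphi\circ U$ vanishes near $\partial P$, and $j'$ is divergence-free. Therefore,
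\[
J'(u'^*\alpha)-J'(u^*\alpha)=J'(U^*\tilde\alpha).
\]

Let $B$ be the set of vertices within distance $5\delta$ of $\supp\curl a$. Only edges starting in $B$ contribute to the right-hand side. Let $A$ be the complement of the set
\[
\{|x|<\tfrac r2\}\cup\{\tfrac14<|x|<\tfrac78\}.
\]
The cycle $c$ lies in $A$. Outside $A$, the two flows thus have the same rates, and both $u$ and $v$ are harmonic. By Lemma \ref{lem:cap}(3) and Equation \eqref{eq:capflat},
\[
\sum_{x\in B}\sum_yk_{xy}|v_y-v_x|^2\lesssim\delta^2 .
\]
For $|\zeta|\leq2\delta$, the $z$-derivatives of the coefficients of $\tilde\alpha$ are $\lesssim\delta$, and their $\zeta$-derivatives are $\lesssim1$. Equation \eqref{eq:ito} and the Cauchy--Schwarz inequality now give
\[
|J'(U^*\tilde\alpha)|\lesssim\sum_{x\in B}\sum_yk_{xy}\bigl(\delta|u_y-u_x|^2+|u_y-u_x||v_y-v_x|+|v_y-v_x|^2\bigr)\lesssim\delta .
\]
Together with Equation \eqref{eq:small}, this contradicts Equation \eqref{eq:two}.
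\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:notflat}]
Among the flows with the prescribed values, let $\mathcal F$ be the set of those for which $P$ is flat. Let $\mathcal G$ be the set of all $j^c$ with $j\in\mathcal F$, $c\in\cW$ and $\pi_j(c)>0$. The flows in $\mathcal G$ have the prescribed values, and by Lemma \ref{lem:rigid}, $P$ is not flat for them. Lemma \ref{lem:lower}, Equation \eqref{eq:balance} and Lemma \ref{lem:upper} give
\[
\PP(\mathcal F)\lesssim\sum_{j\in\mathcal F}\sum_{c\in\cW}\PP(j)\pi_j(c)
\leq\sum_{j'\in\mathcal G}\sum_{c'\in\cW}\PP(j')\pi_{j'}(c')\lesssim\PP(\mathcal G).
\]
This implies the assertion.
\end{proof}

\section{The divergence of the stiffness}\label{sec:main}

We return to the unit square, and $u$ again denotes the map of Proposition \ref{prop:ward}. We cut each face of $\Lambda$ into two triangles, extend $u$ affinely to these, and let $u$ be the identity outside $[0,1]^2$.

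\subsection{Small energy forces flatness}

From now on $C_0$ is fixed, and the exponents implicit in $\lesssim$ may depend on it. In particular, $\delta^{-1}\lesssim1$ and $\kappa^{-1}\lesssim1$. Let $n=\lfloor\log_2L\rfloor$.

For each half-open dyadic square $Q\subseteq[0,1)^2$ of side $2^{-d}$, where $d\leq n/4$, we fix a family of at least $n^4/C$ congruent lattice squares, called the \emph{tiles} of $Q$. We require that they are centred at vertices, have disjoint interiors and side between $\frac12n^{-2}2^{-d}$ and $n^{-2}2^{-d}$, and that $2P\subseteq Q$ for each tile $P$.

The following statement is deterministic. It is a form of quantitative differentiation, in the spirit of \cite{Do}.

\begin{proposition}\label{prop:diff}
There is an absolute constant $C_1$ with the following property. If $n\geq M^{C_1}$ and $\cE(u)\leq M^{1/4}$, then for some $Q$, the fraction of the tiles of $Q$ that are not flat is less than $\kappa/2$.
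\end{proposition}

\begin{proof}
Put $\eps=n^{-1/2}$ and $\ell=\lceil100\log_2n\rceil$. No implicit exponent below depends on $C_1$. By taking $C_1$ large, we can therefore make each error $\lesssim\sqrt\eps$ smaller than any given power of $\delta$.

\emph{Choice of the scale.} Define the measure $m$ on $\Lambda^\circ$ from $u$ as before. Let
\[
\nu_i=|\nabla u|^2dx+\zeta_i^tm\,\zeta_i\quad(0\leq i\leq3),\qquad\nu=\sum_i\nu_i,
\]
where the vectors $\zeta_i$ are $0$, $e_1$, $e_2$ and $e_1+e_2$. The mass of $\nu$ in the unit square is at most $M_0:=C_sM^{1/4}$.

Write $F_Q$ for the mean of $\nabla u$ over a dyadic square $Q$. Write $\nu_{i,Q}$, $\nu_Q$ and $m_Q$ for the masses of $Q$ divided by its area $|Q|$. Let $F_d$ be the function equal to $F_Q$ on each square of generation $d$. Set
\[
\Psi(Q)=|F_Q|^2+\sum_i\frac{|F_Q|^4}{\nu_{i,Q}}\leq5|F_Q|^2,\qquad D(Q)=\langle\Psi(Q')\rangle-\Psi(Q).
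\]
Here $0/0=0$, and $\langle\cdot\rangle$ is the average over the descendants $Q'$ of $Q$ after $\ell$ generations.

By convexity, each of the five terms of $\Psi$ makes a non-negative contribution to $D(Q)$. The sums $\sum|Q|D(Q)$ over the generations $0,\ell,2\ell,\dotsc$ telescope, with total at most $5M_0$. Hence there is a generation $d\leq n/4$ in which
\begin{equation}\label{eq:defect}
\sum_Q|Q|\,D(Q)\leq\eps .
\end{equation}
In particular, $\|F_{d+\ell}-F_d\|_2\leq\sqrt\eps$.

\emph{Choice of the square.} Let $\phi_b$ be a radial mollifier of width $b$. We use two elementary estimates. If $G$ has mean zero on each dyadic square of side $b'\leq b$, then
\begin{equation}\label{eq:moll}
\|G*\phi_b\|_2\leq C(b'/b)\|G\|_2 .
\end{equation}
If $G$ is constant on the dyadic squares of side $b'\geq b$, then $\|G*\phi_b-G\|_2\leq C\sqrt{b/b'}\,\|G\|_2$.

Apply these to $\nabla u-F_{d+\ell}$ and to $F_d-I$, with $b=2^{-d}n^{-50}$. We obtain $\|\nabla(u*\phi_b)-F_d\|_2\lesssim\sqrt\eps$. The map $u*\phi_b$ is the identity outside a compact set, so the integral of $\det\nabla(u*\phi_b)-1$ vanishes. It follows that $\sum_Q|Q|\det F_Q\geq\frac12$. By Equation \eqref{eq:defect}, some $Q$ of generation $d$ therefore satisfies
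\[
\det F_Q>\frac{\nu_Q}{8M_0}+\frac{D(Q)}{8\eps}.
\]

Fix this $Q$, and multiply $u$ by a scalar so that $|F_Q|=1$. Then
\[
1\leq\nu_{i,Q}\leq4M_0,\qquad D(Q)\leq4\eps,\qquad|F_Q^{-1}|\leq8M_0 .
\]
The first term of $D(Q)$ gives $\langle|F_{Q'}-F_Q|^2\rangle\leq4\eps$. With $\lambda_i=\langle|F_{Q'}|^2\rangle/\nu_{i,Q}$, the other terms give
\[
\Bigl\langle\frac{(|F_{Q'}|^2-\lambda_i\nu_{i,Q'})^2}{\nu_{i,Q'}}\Bigr\rangle
=\Bigl\langle\frac{|F_{Q'}|^4}{\nu_{i,Q'}}\Bigr\rangle-\frac{\langle|F_{Q'}|^2\rangle^2}{\nu_{i,Q}}\leq4\eps .
\]
By the Cauchy--Schwarz inequality, these two bounds imply $\langle|\nu_{i,Q'}-\nu_{i,Q}|\rangle\lesssim\sqrt\eps$. The entries of $m$ are linear combinations of the $\nu_i$, so $\langle|m_{Q'}-m_Q|\rangle\lesssim\sqrt\eps$.

Now replace $u$ by the harmonic map $F_Q^{-1}u$, and let $\Sigma$ be the new value of $m_Q$. Then $0\leq\Sigma\leq CM_0^3\leq M$. Let $\bar m$ be the function equal to $m_{Q'}$ on each $Q'$. The means over $Q$ of the three functions
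\begin{equation}\label{eq:three}
\eps^{-1}|F_{d+\ell}-I|^2,\qquad\eps^{-1/2}|\bar m-\Sigma|,\qquad|\nabla u|^2
\end{equation}
are $\lesssim1$.

\emph{Flatness of the tiles.} The squares $2P$ have bounded overlap, and their total area is at least $|Q|/C$. By Markov's inequality, the means of the functions \eqref{eq:three} over $2P$ are $\lesssim1$ for all tiles $P$, apart from a fraction less than $\kappa/2$. We show that every such tile is flat. Rescale the domain and the target by the same factor, so that $P=[-1,1]^2$. The squares $Q'$ then have side at most $Cn^{-98}$.

The squares $Q'$ that meet the boundary of a cell have total area at most $Cn^{-98}/\delta$. Hence
\[
\sum_{\text{cells }S}|m(S)-\delta^2\Sigma|\leq C\int_{2P}|\bar m-\Sigma|+CMn^{-98}/\delta\lesssim\sqrt\eps .
\]
This gives the second condition in Equation \eqref{eq:flat}.

For the first, let $v=u-x-v_0$, where $v_0$ is a constant, and take $b=n^{-49}$. All norms will be in $L^2(\frac32P)$. We have $\|v-v*\phi_b\|\lesssim b$, and Equation \eqref{eq:moll} gives $\|\nabla v*\phi_b\|\lesssim\sqrt\eps$. By the Poincar\'e inequality, $\|v\|\lesssim\sqrt\eps$ for a suitable $v_0$. Also $\|\nabla v\|\lesssim1$.

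Let $x$ be a vertex of $P$. Among the lattice squares centred at $x$ with half side between $\delta/10$ and $\delta/5$, there is one on whose boundary $\Gamma$
\[
\int_\Gamma|v|^2\lesssim\eps,\qquad\int_\Gamma|v'|^2\lesssim1,
\]
where $v'$ is the derivative along $\Gamma$. Hence $\max_\Gamma|v|^2\lesssim\sqrt\eps$, so $|v|\leq\delta/2$ on $\Gamma$. Since $u$ is harmonic, $u(x)$ is an average of its values on $\Gamma$. Therefore $|v(x)|\leq\delta/2+\sqrt2\,\delta/5<\delta$, and $u-v_0$ satisfies Equation \eqref{eq:flat}.
\end{proof}

\subsection{The supersphere}

\begin{theorem}\label{th:main}
There is an absolute constant $\gamma>0$ with the following property. For every admissible weight $f$, there is $L_0$ such that the stiffness of the model \eqref{eq:Z} satisfies
\[
K_L\geq(\log L)^\gamma\qquad\text{for all }L\geq L_0 .
\]
In particular, this holds for $f(t)=e^{\beta t}$ and every $\beta>0$.
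\end{theorem}

\begin{proof}
Let $M=\lfloor n^{1/C_1}\rfloor$, with $C_1$ enlarged so that $\kappa\geq1/n$. For large $L$, the tiles are large enough for Proposition \ref{prop:notflat} to apply. By that proposition, each tile of $Q$ fails to be flat with probability at least $\kappa$, conditionally on the status of all other tiles of $Q$. The number of non-flat tiles therefore dominates a binomial variable. By Chernoff's bound, their fraction is less than $\kappa/2$ with probability at most $e^{-n^3/C}$.

There are at most $L$ squares $Q$. Proposition \ref{prop:diff} thus gives
\[
\PP\bigl(\cE(u)\leq M^{1/4}\bigr)\leq Le^{-n^3/C}\leq\tfrac12 .
\]
By Equation \eqref{eq:ward}, $K_L\geq\frac14M^{1/4}$. The assertion follows with $\gamma=1/(5C_1)$.
\end{proof}

\begin{corollary}\label{cor:loops}
At each vertex of $\Lambda^\circ$, join the four edges into two pairs. Choose the pairings uniformly among all configurations without closed loops. The edges then form strands with endpoints $a,b\in\partial\Lambda$, and for large $L$,
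\[
E\sum_{\text{strands}}|a-b|^2\geq2(\log L)^\gamma .
\]
\end{corollary}

\begin{proof}
Take $f(t)=t$ and use the standard loop expansion \cite{RS,JRS}. By invariance, the integral of $S^{\otimes4}$ is a multiple of the sum over the three pairings. A closed loop receives the weight $2-2=0$, and a strand receives the weight $S_a\cdot S_b=\cos(\eps(a_1-b_1))$. Hence $K_L=E\sum(a_1-b_1)^2$. The same holds for the second coordinate, by symmetry.
\end{proof}

\subsection{The universal cover}

On the universal cover of $\mathbb S^{1|2}$, the angle $\theta$ ranges over $\R$. For $\beta>0$, we define the edge weight by the right-hand side of Equation \eqref{eq:edge}, with the sum replaced by an integral over $j\in\R$, and with
\begin{equation}\label{eq:heat}
g(j)=e^{-j^2/2\beta},\qquad w(j)=\frac{g(j-1)-g(j+1)}j=\frac{e^{-1/2\beta}}\beta\int_{-1}^1e^{-j^2/2\beta+\lambda j/\beta}\,d\lambda .
\end{equation}
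Equation \eqref{eq:shift} holds, which expresses the invariance of this weight. It is the heat kernel action: the shift operator takes it to the Gaussian on the line. Let $\tilde K_L$ be the corresponding stiffness.

Subsections \ref{subs:flows} and \ref{subs:rev} remain valid, with the same proofs. The flows are now real-valued, and $\PP$ has a density with respect to Lebesgue measure on the space of flows. Moreover, $k_{xy}+k_{yx}=j_{xy}\coth(j_{xy}/\beta)\geq\beta$.

\begin{theorem}\label{th:cover}
For every $\beta>0$ and all $L\geq L_0(\beta)$, we have $\tilde K_L\geq C^{-1}\sqrt{\beta\log L}$.
\end{theorem}

\begin{proof}
Write $j_{xy}$ as the difference of the values of a height function $h$ on the faces to the left and to the right of $(x,y)$. We normalize $h$ to vanish on a corner face. The idea is to evaluate $h$ at a point that is uniform in harmonic coordinates, and to estimate the result in two ways.

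\emph{A random triangle.} Given $j$, sample a spanning forest $\mathsf T$ oriented towards $\partial\Lambda$, with probability $k(\mathsf T)/T(j)$. For a positively oriented triangle $\tau$ of our triangulation, let $a_{\mathsf T}(\tau)$ be the signed area of the triangle spanned by the roots of its three vertices. If these roots are distinct, the three branches are disjoint, so the roots have the same cyclic order as the vertices. Hence $a_{\mathsf T}(\tau)\geq0$. The root map is the identity on $\partial\Lambda$, so $\sum_\tau a_{\mathsf T}(\tau)=1$.

By Wilson's algorithm and Fomin's identity \cite{Fo,LL}, for vertices $x_i$ and boundary vertices $b_l$,
\[
\det\bigl(P(\text{the root of }x_i\text{ is }b_l)\bigr)_{i,l=1}^3=E\det\bigl(\mathbf 1\{\text{the root of }x_i\text{ is }b_l\}\bigr)_{i,l=1}^3 .
\]
Since $u(x)$ is the mean of the root of $x$, the Cauchy--Binet formula shows that the signed area of $u(\tau)$ is the conditional mean of $a_{\mathsf T}(\tau)$ given $j$. In particular, it is non-negative. As $u$ has degree one, the triangles $u(\tau)$ tile the unit square.

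Now sample $\tau$ with probability $a_{\mathsf T}(\tau)$. Given $j$, it has the law of the triangle whose image contains a uniform point $z\in[0,1]^2$. Let $B$ be the lattice square of half side $\lfloor\sqrt L\rfloor$ spacings around a vertex of $\tau$.

\emph{The height at $\tau$ fluctuates.} Suppose $B\subseteq\Lambda^\circ$. Condition on $\mathsf T$, on $\tau$, and on the heights of the faces not contained in $B$. The remaining heights have the density $\prod_{e\in\mathsf T}g(j_e-1)\prod_{e\notin\mathsf T}w(j_e)$, up to normalization. By Equation \eqref{eq:heat}, this is a mixture of translates of a discrete Gaussian free field, whose variance at $\tau$ is at least $C^{-1}\beta\log L$. Thus, for any function $\eta_B$ of the conditioning data and any $R>0$,
\begin{equation}\label{eq:anti}
\PP\bigl(B\subseteq\Lambda^\circ,\ |h(\tau)-\eta_B|\leq R\bigr)\leq\frac{CR}{\sqrt{\beta\log L}} .
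\end{equation}

\emph{Small energy fixes the height at $\tau$.} Let $M\leq\sqrt{\beta\log L}$, and fix a flow with $\cE(u)\leq M$. Put $H=h(\tau)$ on $u(\tau)$. For a smooth form $\alpha=a\cdot dz$, Stokes's theorem and Equation \eqref{eq:ito} give
\begin{equation}\label{eq:stokes}
\int H\,d\alpha=\oint_{\partial[0,1]^2}h\,\alpha+\sum_{x\in\partial\Lambda}a(x)\cdot\cL u(x)+\int\nabla a:\tilde m .
\end{equation}
Here $\tilde m$ is a matrix-valued measure, independent of $\alpha$, of total variation at most $M$.

Let $\alpha_z$ be the angle form around $z$, divided by $2\pi$, and let $\alpha_0$ be this form for the centre of the square. For $z\in[\frac14,\frac34]^2$, the difference $\alpha_z-\alpha_0$ is exact outside $[\frac14,\frac34]^2$. Adding an exact form with uniformly bounded derivatives, we can therefore make $\alpha_z$ agree with $\alpha_0$ near the boundary.

Mollify the resulting form in $z$ and insert it into Equation \eqref{eq:stokes}. The left-hand side becomes a mollification of $H$. The two boundary terms add up to a number $\eta$ that is independent of $z$. Up to an error $CM$, the last term is a combination of second-order Riesz transforms of the mollified measure $\tilde m$. These operators are of weak type $(1,1)$ \cite[Chapter II]{St}. Removing the mollifier, we find that
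\[
|H(z)-\eta|\leq CM\quad\text{on at least half of }[\tfrac14,\tfrac34]^2 .
\]

Let $z$ be such a point, with $z\in u(\tau)$. Among the lattice squares concentric with $B$, of half side between $L^{1/2}$ and $L^{3/4}$ spacings, there is one on whose boundary $u$ oscillates by at most $C\sqrt{(1+M/\beta)/\log L}$. This follows from the Cauchy--Schwarz inequality. By the maximum principle, $\osc_Bu$ exceeds this bound by at most $CL^{-1/4}$. For large $L$, the set $u(B)$ therefore has distance at least $\frac18$ from the boundary. In particular, $B\subseteq\Lambda^\circ$. As $u$ is a martingale along excursions, the $\NN$-measure of those that hit $B$ is at most $64M$.

In the terms $\cL u(x)=\sum_yk_{xy}(u_y-x)$ occurring in $\eta$, replace $u_y$ by the expectation of the exit point from $y$, restricted to the paths that avoid $B$. Call the result $\eta_B$. It depends only on the heights of the faces not contained in $B$, and $|\eta-\eta_B|\leq CM$. Hence $|h(\tau)-\eta_B|\leq CM$.

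\emph{Conclusion.} The points $z$ just considered fill an area of at least $\frac18$. By Equation \eqref{eq:anti},
\[
\tfrac18\,\PP\bigl(\cE(u)\leq M\bigr)\leq\frac{CM}{\sqrt{\beta\log L}} .
\]
Take $M$ to be a small multiple of $\sqrt{\beta\log L}$, so that the probability is at most $\frac12$. Equation \eqref{eq:ward} then gives $\tilde K_L\geq M/4$.
\end{proof}

\end{document}
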